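\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\intO}[1]{\int_\Omega #1\,{\rm d}x}
\newcommand{\Step}[1]{\medskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\tr}{tr}

\title{Onsager's conjecture for the Euler-Korteweg-Poisson system}
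\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $1/3$ is the critical H\"older exponent for the energy balance of the Euler-Korteweg-Poisson system on the three-dimensional torus, away from vacuum, for every capillarity and every pressure law. If the momentum and the density gradient are of class $C^\beta$ with $\beta>1/3$, the energy balance holds. If $\beta<1/3$, every smooth positive function of time and space with constant mass is the density of uncountably many solutions with momentum in $C^\beta$, which share their initial data and lose energy at any prescribed smooth rate. For $\beta<1/4$ the dissipation can be prescribed pointwise, so the local energy inequality does not restore uniqueness either. The results cover both capillary and quantum fluids.
\end{abstract}

\section{Introduction}

We study the \textsc{Euler-Korteweg-Poisson system} for a density $\vr$ and a momentum $J$ on $[0,T]\times\Omega$, $\Omega=\R^3/\Z^3$:
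\begin{gather}
\partial_t\vr+\Div J=0,\label{i1}\\
\partial_tJ+\Div\Big(\frac{J\otimes J}{\vr}\Big)+\nabla p(\vr)=-\alpha J+\vr\nabla\Big(K(\vr)\Delta\vr+\frac12K'(\vr)|\nabla\vr|^2\Big)+\vr\nabla V,\label{i2}\\
\Delta V=\vr-\intO{\vr},\qquad\intO{V}=0.\label{i3}
\end{gather}
Here $\alpha\ge0$, and $K>0$ and $p$ are smooth on $(0,\infty)$. The pressure need not be monotone. A constant $K$ describes a capillary fluid, and $K=c/\vr$ gives quantum hydrodynamics, see Antonelli and Marcati \cite{AM}. With $\chi(\vr)=\vr K(\vr)$ and $\Xi'=\chi$, equation \eqref{i2} has the conservative form
\begin{gather}
\partial_tJ+\Div\mathcal T(\vr,\nabla\vr,J)-\nabla\Delta\Xi(\vr)=-\alpha J+\vr\nabla V,\label{i4}\\
\mathcal T=\frac{J\otimes J}\vr+K\nabla\vr\otimes\nabla\vr+\Big(p+\frac12\chi'|\nabla\vr|^2\Big)\I.\notag
\end{gather}

\subsection{Energy}

Let $\vr P''(\vr)=p'(\vr)$ and
\[
E=\frac{|J|^2}{2\vr}+P(\vr)+\frac12K(\vr)|\nabla\vr|^2+\frac12|\nabla V|^2.
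\]
Smooth solutions obey the energy balance
\begin{equation}\label{i5}
\frac{\rm d}{{\rm d}t}\intO{E}+\alpha\intO{\frac{|J|^2}\vr}=0.
\end{equation}
When the density is smooth, we can also write \eqref{i2} as
\begin{gather}
(\partial_t+\alpha)J+\Div\Big(\frac{J\otimes J}\vr\Big)=\vr\nabla h,\label{i6}\\
h=K(\vr)\Delta\vr+\tfrac12K'(\vr)|\nabla\vr|^2-P'(\vr)+V.\label{i7}
\end{gather}
For smooth $\vr$ and continuous $J$ we define the \emph{local dissipation} as the distribution
\[
\cD[\vr,J]=J\cdot\nabla h-(\partial_t+2\alpha)\frac{|J|^2}{2\vr}-\Div\frac{|J|^2J}{2\vr^2}.
\]
By \eqref{i1} and \eqref{i3},
\begin{equation}\label{i8}
\partial_tE+\Div\Big(\frac{|J|^2J}{2\vr^2}-hJ-K\partial_t\vr\nabla\vr-V\nabla\partial_tV\Big)+\alpha\frac{|J|^2}\vr=-\cD[\vr,J].
\end{equation}
Thus $\cD[\vr,J]\ge0$ is the \emph{local energy inequality}.

\subsection{Weak solutions}

\begin{Definition}
In this paper a \emph{weak solution} is a pair $(\vr,J)$ such that $\vr>0$, $\nabla\vr$ and $J$ are continuous on $[0,T]\times\Omega$ and \eqref{i1}, \eqref{i3}, \eqref{i4} hold in distributions. It is \emph{dissipative} if the left-hand side of \eqref{i5} is non-positive.
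\end{Definition}

Donatelli, Feireisl and Marcati \cite{DFM} carried the convex integration of De Lellis and Sz\'ekelyhidi \cite{DS1} over to \eqref{i1}--\eqref{i3}. For suitable initial momenta they found infinitely many solutions satisfying the energy inequality, with a momentum that is only bounded. D\c ebiec, Gwiazda, \'Swierczewska-Gwiazda and Tzavaras \cite{DGST} then raised Onsager's question for this system: how much regularity forces the energy balance? They proved a sufficient condition, which requires the velocity and also $\Delta\vr$ to be bounded and to lie in Besov spaces.

For the incompressible Euler equations the critical exponent is $1/3$. Conservation above it is due to Constantin, E and Titi \cite{CET}. The counterexamples below it, in a program begun in \cite{DS2}, are due to Isett \cite{I1} and Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV}; see \cite{DRS} for non-uniqueness. Mao and Qu \cite{MQ} recently reached the exponent $1/3$ for the isentropic Euler system, without an energy inequality. Their density is only H\"older continuous, which is not enough to define the Korteweg tensor. H\"older solutions with the local energy inequality were first built by Isett \cite{I2}. The best published range known to us is $\beta<1/7$, due to De Lellis and Kwon \cite{DK} and, for the isentropic system with smooth density, to Giri and Kwon \cite{GK}. In the $L^3$-based Besov scale the exponent $1/3$ was reached in \cite{GKN}.

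We prove both halves of Onsager's conjecture for \eqref{i1}--\eqref{i3}, with regularity measured on the variables $\nabla\vr$ and $J$ that enter the energy.

Below $1/3$ we keep the density fixed, as in \cite{DFM,GK}. There is then no pressure to adjust, and the gluing method of \cite{I1} is not available. We use the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DaS}. Their tubes are deformed by the flow and have to be replaced regularly, and old and new tubes must never meet. We make the exchange inside thin, rapidly moving fronts, where all tubes are tangent to one transported foliation and can be placed on different leaves. The resulting oscillation of the stress is balanced by a small corrector, in the spirit of Cheskidov and Luo \cite{CL} and Giri and Radu \cite{GR}. The remaining errors are absorbed by a finite iteration of the kind introduced by K\"all\'en \cite{Ka}. The energy current is cancelled by cubic moments, as in \cite{I2,DK}.

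Above $1/3$ the obstacle is the third-order term in \eqref{i4}. Unless $\chi$ is constant, the commutator method of \cite{CET} with a spatial mollifier requires $\beta>1/2$. We use a space-time mollifier adapted to the dispersion relation.

The ill posedness results are stated in Section \ref{m}. In Section \ref{c} they are reduced to an oscillatory lemma, which is proved in Section \ref{o}. The energy balance for $\beta>1/3$ is Theorem \ref{Te} in Section \ref{e}.

\section{Ill posedness below the exponent $1/3$}\label{m}

\begin{Theorem}\label{T1}
Let $T>0$ and $\vr,\cD\in C^\infty([0,T]\times\Omega)$, where $\vr>0$ and $\intO{\vr}$ is constant in time. Let $0<\beta<1/3$.

Then there are $J_0\in C^\beta(\Omega;\R^3)$ and uncountably many $J\in C^\beta([0,T]\times\Omega;\R^3)$ with $J(0,\cdot)=J_0$ such that $(\vr,J)$ is a weak solution of \eqref{i1}--\eqref{i3} and
\begin{equation}\label{m1}
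\frac{\rm d}{{\rm d}t}\intO{E}+\alpha\intO{\frac{|J|^2}\vr}=-\intO{\cD}.
\end{equation}
For every $\tau>0$, uncountably many of them are distinct on $[0,\tau]$. If $\beta<1/4$, we can require in addition that $\cD[\vr,J]=\cD$.
\end{Theorem}

This follows from an approximation theorem in which $h$ is an arbitrary smooth function.

\begin{Definition}
Let $\vr>0$ and $h$ be smooth on $[0,T]\times\Omega$. A \emph{subsolution with dissipation $\cD$} consists of smooth vector fields $\bar J,\bar Q$ and a smooth symmetric matrix field $\bar M>\bar J\otimes\bar J/\vr$ such that
\begin{equation}\label{m2}
\begin{gathered}
\partial_t\vr+\Div\bar J=0,\qquad(\partial_t+\alpha)\bar J+\Div\bar M=\vr\nabla h,\\
\tfrac12(\partial_t+2\alpha)\tr\bar M+\Div\bar Q=\bar J\cdot\nabla h-\cD.
\end{gathered}
\end{equation}
\end{Definition}

\begin{Theorem}\label{T2}
Let a subsolution with dissipation $\cD$ be given, and let $0<\beta<1/3$, $\ep>0$. Then there is a family of solutions $J\in C^\beta([0,T]\times\Omega;\R^3)$ of \eqref{i1}, \eqref{i6} with a common initial value, uncountably many of them distinct on every interval $[0,\tau]$, such that
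\[
\intO{\frac{|J|^2}\vr}=\intO{\tr\bar M},\qquad\|J-\bar J\|_{H^{-1}(\Omega)}<\ep\quad\text{for all }t\in[0,T].
\]
If $\beta<1/4$, we can require in addition that $\cD[\vr,J]=\cD$.
\end{Theorem}

To deduce Theorem \ref{T1}, define $h$ by \eqref{i7} and put $\bar J=-\nabla\Delta^{-1}\partial_t\vr$. The field $\vr\nabla h-(\partial_t+\alpha)\bar J$ has zero mean, by the conservative form \eqref{i4} and $\intO{\vr\nabla V}=0$. Hence it equals $\Div M_0$ for a smooth symmetric $M_0$. Take $\bar M=M_0+g(t)\I$. The spatial mean of the last equation in \eqref{m2} prescribes $g'+2\alpha g$, and the rest of that equation is solved by a gradient $\bar Q$. If $g(0)$ is large, then $\bar M>\bar J\otimes\bar J/\vr$ on $[0,T]$. Theorem \ref{T2} and \eqref{i8} give \eqref{m1}.

\begin{Corollary}
Let $\beta<1/3$. Every smooth solution $(\vr,\bar J)$ of \eqref{i1}--\eqref{i3} on $[0,T]$ with $\vr>0$ is a limit in $C([0,T];L^2)$ of strictly dissipative solutions $(\vr,J)$ with $J\in C^\beta$, each of which shares its initial data with uncountably many others. For $\beta<1/4$ they satisfy the local energy inequality strictly.
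\end{Corollary}

Indeed, $\bar M=\bar J\otimes\bar J/\vr+\delta e^{-(2\alpha+1)t}\I$ and $\bar Q=|\bar J|^2\bar J/(2\vr^2)$ define a subsolution with $\cD>0$ for every $\delta>0$. The solutions of Theorem \ref{T2} satisfy $\intO{|J-\bar J|^2/\vr}\le3\delta+C\ep$.

\section{Convex integration}\label{c}

\subsection{States and waves}

A \emph{state} is a collection $(\vr,h,J,M,Q)$ of smooth, spatially periodic fields defined for all $t\in\R$, with $\vr>0$ and $M$ symmetric. It is not required to solve any equation. We write $S[v]=Sv+\frac12(\tr S)v$ and attach to a state
\[
v=\frac J\vr,\qquad S=M-\vr v\otimes v,\qquad q=Q-\tfrac12\vr|v|^2v-S[v],\qquad D=\partial_t+v\cdot\nabla.
\]
A \emph{wave} is an increment $(u,\dot M,\dot Q)$ of $(J,M,Q)$ such that
\begin{equation}\label{c1}
\begin{gathered}
\Div u=0,\qquad(\partial_t+\alpha)u+\Div\dot M=0,\qquad\int\tr\dot M\,{\rm d}x=0,\\
\tfrac12(\partial_t+2\alpha)\tr\dot M+\Div(\dot Q-hu)=0.
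\end{gathered}
\end{equation}
We describe it by $(u,X,r)$, where
\[
\dot M=u\otimes v+v\otimes u+X,\qquad\dot Q=\tfrac12|v|^2u+(u\cdot v)v+X[v]+r.
\]
With $w=u/\vr$, adding the wave produces a state with
\begin{equation}\label{c2}
v'=v+w,\qquad S'=S+X-\vr w\otimes w,\qquad q'=q+r-\tfrac12\vr|w|^2w-S'[w].
\end{equation}
Our aim is to drive $S$, and for the local statement also $q$, to zero by adding waves.

\subsection{Bounds in moving frames}

Given $v$, a time scale $\tau$, a length scale $\ell$ and a point $z=(t,x)$, put
\[
L_z(s,x')=(t+\tau s,\ x+\tau s\,v(z)+\ell x'),\qquad
\|f\|_{v,\tau,\ell}=\sup_z\sup_\gamma\frac{|\partial^\gamma(f\circ L_z)(0)|}{|\gamma|!^2}.
\]
These Gevrey norms let us avoid any loss of derivatives. For $\tau=\ell=1$ and $\Lambda\ge1$ we write $f=O(\ep;\Lambda)$ if
\begin{equation}\label{c3}
|\partial^\gamma(f\circ L_z)(0)|\le C^{|\gamma|+1}|\gamma|!^2\,\ep\Lambda^{|\gamma|}\quad\text{for all }z,\gamma,
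\end{equation}
and we abbreviate $O(\ep)=O(\ep;1)$. A \emph{profile} is a function that also depends on an auxiliary periodic variable. Derivatives in that variable are counted in $\gamma$ but carry no factor $\Lambda$, and $\av\cdot$ is the mean over it. We use the following rules.

\begin{itemize}
\item[(G1)] Sizes multiply under products, and $f=O(\ep;\Lambda)$ implies $\nabla f=O(\ep\Lambda;\Lambda)$. The class $O(1;\Lambda)$ is stable under real analytic functions on compact subsets of their domains.
\item[(G2)] The meaning of \eqref{c3} is unchanged if a bounded field is added to $v$.
\item[(G3)] Let $\nabla v,Dv=O(\Lambda;\Lambda)$ and $f=O(\ep;\Lambda)$. Then $Df=O(\ep\Lambda;\Lambda)$. If $f$ is a profile and $\nabla\Phi,D\Phi=O(\Lambda';\Lambda')$ with $\Lambda'\ge\Lambda$, then $f(t,x,\Phi)=O(\ep;\Lambda')$.
\item[(G4)] Let $\nabla v,Dv=O(1)$, and consider a time interval of bounded length starting at $t_0$. If $Df=O(\ep)$ and $f(t_0)=0$, then $f=O(\ep)$. If $D\Phi=0$ and $\Phi(t_0)=x$, then $\nabla\Phi=O(1)$.
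\end{itemize}

The first rule is standard, and the second is a bounded linear change of variables. For the others, scale to $\Lambda=1$. The function $g(s)=v(L_z(s,0))-v(z)$ solves $g'=Dv-(g\cdot\nabla)v$ with $g(0)=0$. Leibniz' rule and induction give Gevrey bounds for its derivatives at $0$. Every other derivative of $v\circ L_z$ is a derivative of $\nabla v$. By Gronwall's lemma, $v\circ L_z-v(z)$ is bounded on bounded sets, so it obeys Gevrey bounds there, uniformly in $z$. In these coordinates $D=\partial_s+(v\circ L_z-v(z))\cdot\nabla_{x'}$. Thus (G3) and (G4) follow from the stability of Gevrey bounds under products, compositions and flows of ordinary differential equations \cite{Ko}.

\subsection{Proof of Theorem \ref{T2}}

The proof rests on two lemmas, proved in Section \ref{o}. Primes refer to the state after the wave has been added.

\begin{Lemma}[Oscillatory lemma]\label{Losc}
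Fix an integer $N\ge4$. Let $n$ be a large integer, $\eta=1/n$, $\lambda=n^N$ and $0\le\delta\le\eta$. Consider a state with an integer spatial period such that
\[
\alpha,\ \vr,\ 1/\vr,\ Dv,\ \alpha v-\nabla h=O(1),\qquad\nabla v,\ S-\I,\ q=O(\eta).
\]
Then there are two waves, each of which gives
\begin{equation}\label{c4}
v'-v=O(1;\lambda),\qquad D'v'=O(n^2;\lambda),\qquad S'-\delta\I,\ q'=O(n^2/\lambda;\lambda).
\end{equation}
On $\{t\le0\}$ the two waves coincide and depend only on the restriction of the state to $\{t\le0\}$. At $t=1$ the two new velocities differ by at least $1/C$ at some point. The constants and the threshold for $n$ depend only on $N$ and on the constants in the hypotheses.
\end{Lemma}

\begin{Lemma}\label{Lstart}
Consider a state on $\R\times\Omega$ with $S>0$ which, for large $|t|$, is independent of $t$ and has $v=0$. For every small $\delta\ge0$ and every integer $\lambda\ge1$ there is a wave with $u=\curl A$, $|A|\le C/\lambda$, such that
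\[
|\partial^\gamma v'|+|\partial^\gamma D'v'|+\lambda|\partial^\gamma(S'-\delta\I)|+\lambda|\partial^\gamma q'|\le C_\gamma\lambda^{|\gamma|}
\]
for all space-time derivatives. The constants do not depend on $\delta$ or $\lambda$.
\end{Lemma}

Let $\sigma=2$ for the main assertion of Theorem \ref{T2}, and $\sigma=3$ for the assertion on $\cD[\vr,J]$. Since $\beta<1/(\sigma+1)$, we can fix an integer $m\geq1$ with
\begin{equation}\label{c5}
\beta<\frac m{(\sigma+1)m+6}.
\end{equation}
For a large integer $n$, set
\[
\lambda=n^{\sigma m+4},\qquad a_k=n^{-mk},\qquad\tau_k=(\lambda n^2)^{-k},\qquad\ell_k=a_k\tau_k,\qquad\delta=a_1^2.
\]
All constants below are independent of $n$ and $k$. If $\sigma=2$, we ignore every statement about $Q$ and $q$, and we apply Lemma \ref{Losc} with $Q$ redefined so that $q=0$.

\Step{1} \emph{The first state.} Extend $\vr$, $h$ and the subsolution to a state as in Lemma \ref{Lstart}, and add the wave of that lemma. Record the result in the variables $\mathbf U=(\vr,h,J,M,Q-hJ)$. Then $|\partial^\gamma\mathbf U|\le C_\gamma\lambda^{|\gamma|}$.

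As $\mathbf U$ is merely smooth, we feed it into the iteration gradually. Let $\Pi_k$ be a smooth Littlewood-Paley projection onto space-time frequencies at most $\nu_k=1/(n\tau_k)$. We construct states $\mathbf U_k$, with $\vr_k=\Pi_k\vr$ and $h_k=\Pi_kh$, such that
\begin{equation}\label{H}
\|\nabla v_k\|_k\le\frac1{n\tau_k},\quad\|D_kv_k\|_k\le\frac{a_k}{\tau_k},\quad\|S_k-a_k^2\I\|_k\le\frac{a_k^2}n,\quad\|q_k\|_k\le\frac{a_k^3}n,
\end{equation}
where $\|\cdot\|_k=\|\cdot\|_{v_k,\tau_k,\ell_k}$, and such that $|v_k|\le1+\sup|v_1|$.

Take $\mathbf U_1=\Pi_1\mathbf U$, which is bounded independently of $n$. For $k=1$ the right-hand sides of \eqref{H} are at least
\begin{equation}\label{c6}
\lambda n,\qquad n^3,\qquad n^3/\lambda,\qquad n^3/\lambda.
\end{equation}
By Bernstein's inequality, the four quantities in \eqref{H} are $O(\lambda n;\lambda n)$. So a derivative of order $j$ contributes at most $C\lambda n(C/n)^j$ to their norms, which suffices when $j$ exceeds some $j_0=j_0(m)$. For $j\le j_0$ we use Lemma \ref{Lstart}, since the $C^{j_0+1}$ norm of $\mathbf U-\Pi_1\mathbf U$ decays faster than any power of $n$. This proves \eqref{H} for $k=1$.

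\Step{2} \emph{The induction.} Measure time, length and velocity in the units $\tau_k$, $\ell_k$ and $a_k$. Then $S_k$ and $h_k$ are divided by $a_k^2$, $q_k$ is divided by $a_k^3$, $\alpha$ becomes $\alpha\tau_k$, and the period is the integer $1/\ell_k$. The field $\alpha v_k-\nabla h_k$ is multiplied by $\tau_k/a_k\le1$. By \eqref{H} and Bernstein's inequality for $\vr_k$ and $\nabla h_k$, Lemma \ref{Losc} applies. Choose one of its two waves according to a bit $\varsigma_k\in\{0,1\}$, call the resulting state $\mathbf U_k'$, and put
\[
\mathbf U_{k+1}=\mathbf U_k'+(\Pi_{k+1}-\Pi_k)\mathbf U.
\]

We first show that the last term is negligible. Since $\nu_k/\lambda\ge n^k$, its size is at most $C_jn^{-kj}$ for every $j$. Taking $j=20(\sigma m+6)$ and using Bernstein's inequality, we see that it is $O(\tau_{k+1}^{10};\lambda n)$. Here values are taken in the original units and derivatives in the frames of stage $k$. In the same sense $\mathbf U_k'=O(1;\lambda n)$, and an ordinary derivative costs at most $C\lambda n/\ell_k\le\tau_{k+1}^{-2}$. Hence the last term changes $v$, $\nabla v$, $Dv$, $S$ and $q$ by $O(\tau_{k+1}^8;\lambda n)$, while all right-hand sides of \eqref{H} at stage $k+1$ exceed $\tau_{k+1}^4$.

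In the units of stage $k$, the bounds required at stage $k+1$ are again at least \eqref{c6}. By \eqref{c4} the actual sizes are $\lambda$, $n^2$, $n^2/\lambda$, $n^2/\lambda$, so each has a spare factor $n$. The new frame is the old one composed with a linear map of norm at most $C/(\lambda n^2)$. Each derivative, which costs at most $C\lambda n$ in the old frame, therefore costs $C/n\le1$ in the new one. Thus \eqref{H} holds at stage $k+1$ if $n$ is large. Moreover,
\begin{equation}\label{c7}
|v_{k+1}-v_k|\le Ca_k,
\end{equation}
which preserves the bound on $|v_k|$ once $C\sum_{k\ge1}a_k\le1$.

\Step{3} \emph{The limit.} By \eqref{H}, $|\nabla_{t,x}v_k|\le C/\tau_k$. Interpolation with \eqref{c7} gives
\[
\|v_{k+1}-v_k\|_{C^\beta}\le Ca_k^{1-\beta}\tau_{k+1}^{-\beta},
\]
which is summable by \eqref{c5}. So $J_k\to J$ in $C^\beta$. Since $S_k,q_k\to0$, we have $M_k\to J\otimes J/\vr$ and $Q_k\to|J|^2J/(2\vr^2)$ uniformly.

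The difference $\mathbf U_k-\Pi_k\mathbf U$ is a sum of waves. In the variables $(J,M,Q-hJ)$ the system \eqref{c1} is linear with constant coefficients. It is therefore satisfied by the difference between the limit and the subsolution. Together with \eqref{m2}, this gives \eqref{i1}, \eqref{i6}, the identity for $\intO{|J|^2/\vr}$ and, if $\sigma=3$, $\cD[\vr,J]=\cD$. By Lemma \ref{Lstart} and \eqref{c7}, $J\to\bar J$ in $C([0,T];H^{-1})$ as $n\to\infty$.

\Step{4} \emph{Non-uniqueness.} By induction, $\mathbf U_k$ is independent of the sequence $(\varsigma_k)$ on $\{t\le0\}$. Hence so is $J(0,\cdot)$. If two sequences first differ at the index $k$, then at time $\tau_k$ the two limit velocities differ somewhere by at least $a_k/C-Ca_{k+1}>0$. Since $\tau_k\to0$, uncountably many solutions are distinct on each interval $[0,\tau]$. This proves Theorem \ref{T2}.

\section{Oscillatory lemma}\label{o}

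\subsection{Potentials for waves}

On matrices, $\Div$ acts on rows and $\curl$ on columns. Put
\[
\Sigma(Z)=\curl Z+(\curl Z)^T,\qquad\inc Y=\curl\big((\curl Y)^T\big).
\]
Then $\Div\Sigma(Z)=\curl\Div Z$. For symmetric $Y$, the matrix $\inc Y$ is symmetric and divergence free, and its trace is $\Div(\nabla\tr Y-\Div Y)$. Let $G=Dv+\alpha v-\nabla h$.

\begin{Lemma}\label{Lpot}
For any state, any periodic symmetric matrix fields $Z,Y$ and any periodic vector field $B$, there is a wave with
\begin{align*}
u&=\curl\Div Z,\\
X&=-\Sigma(DZ)+\inc Y+\mathcal R_1(Z,\nabla Z),\\
r&=-\tfrac12D(\nabla\tr Y-\Div Y)+\curl B+\mathcal R_2(Z,\nabla Z,DZ,\nabla Y).
\end{align*}
The $\mathcal R_i$ are universal linear expressions. Their coefficients are sums of polynomials in $\alpha$ and $\nabla v$, each multiplied by at most one entry of $\nabla^2v$, $D\nabla v$ or $G$.
\end{Lemma}

\begin{proof}
Let $D^*f=Df+f\Div v$. If $\Div u=0$, the two evolution equations in \eqref{c1} are equivalent to
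\begin{gather}
(D^*+\alpha)u+(u\cdot\nabla)v+\Div X=0,\label{o1}\\
\tfrac12(D^*+2\alpha)\tr X+X:\nabla v+u\cdot G+\Div r=0.\label{o2}
\end{gather}
Here \eqref{o2} is the last equation of \eqref{c1} minus the scalar product of \eqref{o1} with $v$.

The operator $\mathcal Lb=D^*b-(b\cdot\nabla)v$ satisfies $\Div\mathcal Lb=D^*\Div b$. Let it act on the rows of $Z$, and set
\[
A=\Div Z,\qquad Z'=(\mathcal L+\alpha)Z,\qquad H_{ij}=(A\times\nabla v_i)_j+(A\times\nabla v_j)_i.
\]
Then $\Div Z'=(D^*+\alpha)A$. For $u=\curl A$, the product rule gives $D^*u+(u\cdot\nabla)v=\curl D^*A+\Div H$. So \eqref{o1} holds with
\[
X=-\Sigma(Z')-H+\inc Y.
\]

Let $\varpi=\curl v$, and let $\equiv$ denote equality up to the divergence of a term of type $\mathcal R_2$. Since $Z$ is symmetric, $\tr\Sigma(Z')$ is the divergence of an expression bilinear in $Z$ and $\nabla v$. Hence $(D^*+2\alpha)\tr\Sigma(Z')\equiv0$. Furthermore,
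\begin{align*}
\tfrac12\tr H&=A\cdot\varpi,&\Sigma(Z'):\nabla v&\equiv-\varpi\cdot(D^*+\alpha)A,\\
H:\nabla v&=A\cdot(\curl Dv-D\varpi),&u\cdot G&\equiv A\cdot(\curl Dv+\alpha\varpi).
\end{align*}
The contribution of $Z$ to the first three terms of \eqref{o2} is therefore
\[
\equiv-(D^*+2\alpha)(A\cdot\varpi)+\varpi\cdot(D^*+\alpha)A+A\cdot D\varpi+\alpha A\cdot\varpi=0.
\]
Since $\inc Y:\nabla v\equiv0$, the contribution of $Y$ is $\equiv\frac12\Div D(\nabla\tr Y-\Div Y)$. This gives \eqref{o2} with $r$ as stated. Finally, $\frac12\tr\dot M$ equals $v\cdot\curl A-A\cdot\varpi$ plus a divergence, so its integral vanishes.
\end{proof}

\subsection{Basic result}

For $d\in\Z^3\setminus\{0\}$, take a thin tube around a closed line of direction $d$ in $\R^3/\Z^3$. Choose a function $W_d(y)$ of Gevrey class $2$, supported in the tube, with
\[
d\cdot\nabla_yW_d=0,\qquad\av{W_d}=0,\qquad\av{W_d^2}=\tfrac12,\qquad\av{W_d^3}=\kappa_d>0.
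\]
A tall narrow bump balanced by a shallow one makes $\kappa_d$ as large as we wish. Let $W_d^\pm$ be translates of $\pm W_d$. For a finite list of directions, generic translates of thin enough tubes are pairwise disjoint.

Given a map $\Phi$ with $\Phi-x$ periodic and $\nabla\Phi$ invertible, put $\xi_d=(\nabla\Phi)^{-1}d$. A \emph{Mikado profile} is a finite sum, with disjoint tubes,
\begin{equation}\label{o3}
U(t,x,y)=\sqrt\vr\sum_dg_d\Big(\sqrt{c_d+s_d}\,W_d^+(y)+\sqrt{c_d-s_d}\,W_d^-(y)\Big)\xi_d,
\end{equation}
where $g_d,c_d,s_d$ depend on $(t,x)$. With $F(c,s)=(c+s)^{3/2}-(c-s)^{3/2}$, we have
\begin{equation}\label{o4}
\frac{\av{U\otimes U}}\vr=\sum_dg_d^2c_d\,\xi_d\otimes\xi_d,\qquad
\frac{\av{|U|^2U}}{2\vr^2}=\sum_d\frac{\kappa_dg_d^3}{2\sqrt\vr}F(c_d,s_d)|\xi_d|^2\xi_d.
\end{equation}

\begin{Lemma}\label{Lmik}
Let $1\le\mu\le\lambda$, with $\lambda$ an integer, and let $0\le\delta\le1$. Consider a state with an integer period and
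\[
\alpha,\ \vr,\ 1/\vr,\ \nabla v=O(1;\mu),\qquad Dv,\ G=O(\mu;\mu).
\]
Let $U_j=O(1;\mu)$ be Mikado profiles, at most two of them active at any time. Suppose that their maps satisfy $\nabla\Phi_j,(\nabla\Phi_j)^{-1},\lambda D\Phi_j=O(1;\mu)$ on the respective time intervals. Assume that no two of the fields $U_j(t,x,\lambda\Phi_j)$ are nonzero at the same point, and that
\begin{equation}\label{o5}
S-\delta\I-\sum_j\frac{\av{U_j\otimes U_j}}\vr=O(1/\lambda;\mu),\qquad q-\sum_j\frac{\av{|U_j|^2U_j}}{2\vr^2}=O(1/\lambda;\mu).
\end{equation}
Then there is a wave, given by formulas local in $(t,x)$, with $u=\curl A$, $|A|\le C/\lambda$, and
\[
u-\sum_jU_j(t,x,\lambda\Phi_j),\quad S'-\delta\I,\quad q'=O(\mu/\lambda;\lambda),\qquad D'v'=O(\mu;\lambda).
\]
The same holds if $C^{|\gamma|+1}|\gamma|!^2$ in \eqref{c3} is replaced throughout by unspecified constants $C_\gamma$.
\end{Lemma}

\begin{proof}
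Fix $j$. A subscript $*$ marks operators built from $\nabla_*=(\nabla\Phi_j)^T\nabla_y$. Since $\xi_d\cdot\nabla_*=d\cdot\nabla_y$ and the tubes are disjoint, the profiles $U_j$,
\[
X_j=\frac{U_j\otimes U_j-\av{U_j\otimes U_j}}\vr,\qquad r_j=\frac{|U_j|^2U_j-\av{|U_j|^2U_j}}{2\vr^2}+\frac{5\delta U_j}{2\vr}
\]
have zero mean and are annihilated by $\Div_*$. Put
\[
Z_j=-(\nabla_*+\nabla_*^T)\curl_*\Delta_*^{-2}U_j,\qquad Y_j=\inc_*\Delta_*^{-2}X_j,\qquad B_j=-\curl_*\Delta_*^{-1}r_j.
\]
Fourier series in $y$ show that these profiles are $O(1;\mu)$ and that
\[
\curl_*\Div_*Z_j=U_j,\qquad\inc_*Y_j=X_j,\qquad\curl_*B_j=r_j.
\]
Apply Lemma \ref{Lpot} with $Z=\lambda^{-2}\sum Z_j$, $Y=\lambda^{-2}\sum Y_j$ and $B=\lambda^{-1}\sum B_j$, where the $j$-th terms are evaluated at $y=\lambda\Phi_j$. On such terms $\nabla$ acts as $\lambda\nabla_*$ plus an operator of cost $\mu$, while $D$ costs only $\mu$. Hence
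\[
(u,X,r)=\sum_j(U_j,X_j,r_j)(t,x,\lambda\Phi_j)+O(\mu/\lambda;\lambda).
\]
Insert this in \eqref{c2}. Products of different $U_j$ vanish and $(\delta\I)[w]=\frac52\delta w$, so \eqref{o5} gives the claims on $S'$ and $q'$. Finally,
\[
D'v'=Dv+Dw+(w\cdot\nabla)v+(w\cdot\nabla)w.
\]
Only the last term could have size $\lambda$. Its leading part vanishes, because $(U_j\cdot\nabla_*)U_j=0$ and because each field $U_j(t,x,\lambda\Phi_j)$ is zero near any point where another one is nonzero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lstart}]
Let $D\Phi=0$, $\Phi(0)=x$. For small $c_0>0$ and $\delta$, the matrices $\nabla\Phi(S-\delta\I)\nabla\Phi^T-c_0\I$ lie in a fixed compact set of positive definite matrices. By Nash's lemma (see \cite[Section 2]{DaS}), every $R$ in such a set is a sum $\sum g_d(R)^2d\otimes d$ over a fixed finite set of integer vectors, with smooth $g_d$. Use these terms in \eqref{o3} with $c_d=1$, $s_d=0$. Add three more terms, with $d=e_1,e_2,e_3$, $g_d=1$ and $c_d=c_0$. Then $\av{U\otimes U}/\vr=S-\delta\I$.

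The vectors $\xi_{e_i}$ form a basis and $\partial_sF(c_0,0)>0$. So, if the $\kappa_{e_i}$ are large, there are smooth $s_{e_i}$ with $|s_{e_i}|\le c_0/2$ and $\av{|U|^2U}/(2\vr^2)=q$. Apply the smooth version of Lemma \ref{Lmik} with $\mu=1$.
\end{proof}

\subsection{Exchanging the tubes}

We now prove Lemma \ref{Losc}. A preliminary wave will bring the state into the form required by Lemma \ref{Lmik}, with $\mu=n^2$. The index of the basis vectors $e_i$ is read modulo $3$.

\Step{1} \emph{Phases and fronts.} For $i\in\Z$, let $\varphi_i^0$ solve $D\varphi_i^0=0$ for $t\in[i-3,i+1]$, with $\varphi_i^0(i-3,x)=x\cdot e_i$. By (G4) and $D\nabla\varphi_i^0=-(\nabla v)^T\nabla\varphi_i^0$, we have $\nabla\varphi_i^0=e_i+O(\eta)$. We will correct $\varphi_i^0$ to a phase $\varphi_i$ and use the maps
\[
\Phi_j=\varphi_je_j+\varphi_{j+1}e_{j+1}+\varphi_{j+2}e_{j+2},\qquad t\in[j-1,j+1].
\]
Note that $\Phi_j\cdot e_{j+1}=\Phi_{j+1}\cdot e_{j+1}=\varphi_{j+1}$.

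We work with profiles $f(t,x,\theta)$, $\theta\in\R/\Z$, that are independent of $\theta$ when ${\rm dist}(t,\Z)\le1/8$. For $t\in[j,j+1]$ they are evaluated at
\[
\theta=n^2t+n\varphi_j^0(t,x).
\]
This gives smooth periodic fields. On profiles, $D$ and $\nabla$ then act as $D+n^2\partial_\theta$ and $\nabla+n\nabla\varphi_j^0\,\partial_\theta$. From now on $\av\cdot$ is the mean in $\theta$.

For $t\in[j,j+1]$ let $\Gamma=t-j-\frac12+\frac14\sin2\pi\theta$. Fix $0<\ep_0\le1/16$ so small that $\{\theta:|\Gamma|<2\ep_0\}$ has measure at most $1/4$ for every $t$. Choose Gevrey functions $\zeta_j,\zeta_{j+1},\omega$ of $\Gamma$, with values in $[0,1]$, such that
\begin{gather*}
\zeta_j^2+\zeta_{j+1}^2=1,\qquad\zeta_j=1\ \text{ if }\Gamma\le-\ep_0,\qquad\zeta_{j+1}=1\ \text{ if }\Gamma\ge\ep_0,\\
\omega=0\ \text{ if }|\Gamma|\le\ep_0,\qquad\omega=1\ \text{ if }|\Gamma|\ge2\ep_0.
\end{gather*}
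All other $\zeta_i$ vanish on $[j,j+1]$. We have $\av{\omega^2}\ge3/4$. Let $d$ run over the nine directions $e_1,e_2,e_3$ and $e_i\pm e_k$, $1\le i<k\le3$. On $[j,j+1]$ put $\omega_d=1$ for $d\in\{e_j,e_{j+2}\}$, and $\omega_d=\omega$ otherwise.

Let $U_j$ be the profile \eqref{o3} for the map $\Phi_j$, with $g_d=\zeta_j\omega_d$. The coefficients $c_d,s_d$ are common to all $j$, and $s_d=0$ unless $d$ is a basis vector. We use one system of tubes for even $j$ and another for odd $j$. By generic translation we arrange that, for each $i$, all tubes of both systems whose direction is a basis vector other than $e_i$ have disjoint projections on the $e_i$-axis.

\emph{The fields $U_j(t,x,\lambda\Phi_j)$ then never overlap, whatever the phases are.} Indeed, where $\zeta_j\zeta_{j+1}\ne0$ we have $\omega=0$, so only the directions $e_j$ and $e_{j+2}$ occur. The two fields can be nonzero only if the same number $\lambda\varphi_{j+1}$ lies in two disjoint subsets of $\R/\Z$.

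\Step{2} \emph{The equations to be solved.} Add the wave of Lemma \ref{Lpot}, and correct the phases, with
\[
Z=\eta^3z,\qquad Y=\eta^3g\,\I,\qquad B=\eta b,\qquad\varphi_i=\varphi_i^0+\eta\bar\phi_i+\eta^3\phi_i,
\]
where $\bar\phi_i$ is independent of $\theta$. A tilde marks the resulting state. The unknowns are the profiles $\cX=(z,g,b,c_d,s_d,\bar\phi_i,\phi_i)$. Let $\cE_1$ and $\cE_2$ be the left-hand sides of \eqref{o5} for $\tilde S$ and $\tilde q$, expressed by \eqref{c2} and \eqref{o4}. Let $\cE_{3,i}=n\tilde D\varphi_i$. These are again profiles, and we want $\cE(\cX)=O(\eta^N)$.

On $[j,j+1]$ write $e=e_j$, and let $e^\times$ be the matrix of the cross product with $e$. If $\cX=O(1)$, then $\xi_d=d+O(\eta)$, and Lemma \ref{Lpot} gives
\begin{gather*}
u=\eta\,e\times(\partial_\theta^2z\,e)+O(\eta^2),\qquad X=-[e^\times,\partial_\theta^2z]+O(\eta),\\
r=-\partial_\theta^2g\,e+e\times\partial_\theta b+O(\eta),
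\end{gather*}
where the bracket is the commutator. The map $z\mapsto[e^\times,z]$ is skew on symmetric matrices, and its kernel is spanned by $\I$ and $e\otimes e$. It is therefore a bijection of
\[
\mathcal V=\{H=H^T:\ \tr H=0,\ e\cdot He=0\}.
\]

Define the reference coefficients
\[
c^0_{e_i\pm e_k}=\frac18,\quad c^0_{e_j}=1-\frac{\omega^2}2,\quad c^0_{e_{j+1}}=\frac1{\av{\omega^2}}-\frac12,\quad c^0_{e_{j+2}}=2-\frac{\omega^2}{\av{\omega^2}}-\frac{\omega^2}2.
\]
They are all at least $1/8$, and the last three equal $1/2$ near integer times. In the basis $e_j,e_{j+1},e_{j+2}$,
\begin{equation}\label{o6}
\sum_d\omega_d^2c_d^0\,d\otimes d={\rm diag}\Big(1,\ \frac{\omega^2}{\av{\omega^2}},\ 2-\frac{\omega^2}{\av{\omega^2}}\Big).
\end{equation}
We split $\cE(\cX)=(\I,0,0)+\cM\cX+\cN(\cX)$, with the linear part
\begin{align*}
\cM_1\cX&=-[e^\times,\partial_\theta^2z]-\sum_d\omega_d^2c_d\,d\otimes d,\\
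\cM_2\cX&=-\partial_\theta^2g\,e+e\times\partial_\theta b-\sum_{i=1}^3\pi_is_{e_i}e_i,\qquad\pi_i=\frac{3\kappa_{e_i}}{2\sqrt\vr}(\zeta_j^3+\zeta_{j+1}^3)\,\omega_{e_i}^3\sqrt{c^0_{e_i}},\\
\cM_{3,i}\cX&=D\bar\phi_i+\partial_\theta\phi_i+\vr^{-1}\big(e\times(\partial_\theta^2z\,e)\big)\cdot e_i.
\end{align*}

\Step{3} \emph{A right inverse of $\cM$.} Given a symmetric profile $H$, with entries $H_{ik}=e_i\cdot He_k$, put
\begin{gather*}
c_{e_i\pm e_k}=\mp\frac{\av{H_{ik}}}{2\av{\omega^2}},\qquad c_{e_{j+1}}=-\frac{\av{H_{j+1,j+1}}}{\av{\omega^2}},\\
c_{e_j}=-H_{jj},\qquad c_{e_{j+2}}=-H_{j+1,j+1}-H_{j+2,j+2}-\omega^2c_{e_{j+1}}.
\end{gather*}
Then $H+\sum\omega_d^2c_d\,d\otimes d$ lies in $\mathcal V$ and has zero mean. So there is a unique $\mathcal V$-valued $z$ with zero mean such that $\cM_1\cX=H$.

To solve $\cM_2\cX=f$, put $s_{e_i}=-\av{f\cdot e_i}/\av{\pi_i}$, noting that $\av{\pi_i}\ge1/C$. Then $f+\sum\pi_is_{e_i}e_i$ has zero mean. Its component along $e$ determines $g$, and the rest determines $b\perp e$, both with zero mean.

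To solve $\cM_{3,i}\cX=f_i$, let $D\bar\phi_i=\av{f_i}$ with $\bar\phi_i(i-3)=0$. The remaining terms have zero mean and determine $\phi_i$ with zero mean.

Near integer times these formulas give $z=0$, $g=0$, $b=0$, $\phi_i=0$ and $c_{e_i}=-H_{ii}$. So they match across integer times and preserve our class of profiles. By (G1) and (G4), the resulting linear operator $\cM^{-1}$ preserves each bound $O(\eta^l)$.

\Step{4} \emph{Iteration.} The matrix \eqref{o6} minus $\I$ lies in $\mathcal V$ and has zero mean. Hence there is $\cX^0=O(1)$, with $c=c^0$ and with $s,g,b,\bar\phi_i$ all zero, such that $(\I,0,0)+\cM\cX^0=0$. For $\cX=\cX^0+O(\eta)$ and $l\ge1$ we have
\begin{equation}\label{o7}
\cN(\cX)=O(\eta),\qquad\cN(\cX+\mathcal H)-\cN(\cX)=O(\eta^{l+1})\quad\text{if }\mathcal H=O(\eta^l).
\end{equation}
Indeed, one part of $\cN$ is the Taylor remainder of $F$ at $(c^0,0)$, which vanishes to second order at $\cX^0$. Every other term contains one of the small factors $\eta$, $\delta$, $S-\I$, $q$, $\nabla\varphi_i^0-e_i$. This factor multiplies an analytic function of given $O(1)$ profiles and of finitely many derivatives of $\cX$. So \eqref{o7} follows from (G1), (G3) and the mean value formula.

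Put $\cX^{l+1}=\cX^l-\cM^{-1}\cE(\cX^l)$. Then $\cE(\cX^{l+1})=\cN(\cX^{l+1})-\cN(\cX^l)$, and induction gives $\cE(\cX^l)=O(\eta^{l+1})$. We take $\cX=\cX^N$. Since $\cX=\cX^0+O(\eta)$, we have $c_d\pm s_d\ge1/10$ for large $n$.

\Step{5} \emph{Conclusion.} Evaluate the profiles at $\theta=n^2t+n\varphi_j^0$, and let $\mu=n^2$. By (G2) and (G3),
\[
\tilde v-v=O(\eta;\mu),\qquad\nabla\tilde v=O(1;\mu),\qquad\tilde D\tilde v=O(n;\mu),\qquad\nabla\Phi_j=\I+O(\eta;\mu).
\]
The bound $\cE=O(\eta^N)$ gives \eqref{o5} and $\lambda\tilde D\Phi_j=O(1;\mu)$. So Lemma \ref{Lmik} applies to the tilde state, and the sum of the two waves satisfies \eqref{c4}.

The only operation used that is not local in $(t,x)$ is the solution of transport equations forward in time. Thus the wave on $\{t\le0\}$ depends only on the state there.

For the second choice of wave, translate the functions $W_d^\pm$ in $U_1$ by a fixed generic vector, so small that all the disjointness properties persist. This leaves \eqref{o4}, and hence the preliminary wave, unchanged. It affects only the times $0<t<2$. At $t=1$ we have $\zeta_1=\omega=1$, so the two versions of $U_1$ differ by at least $1/C$ at some fixed $y$, for all $x$. The map $x\mapsto\lambda\Phi_1(1,x)$ is onto, so this value of $y$ is attained. Lemma \ref{Losc} is proved.

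\section{Energy balance above the exponent $1/3$}\label{e}

Let $(\vr,J)$ be a weak solution such that $U=(\vr,\nabla\vr,J)$ is bounded in $C^\beta(\Omega)$, uniformly in time, with $\beta>1/3$. We may assume $\beta\le1/2$. In this section $O(\cdot)$ denotes an ordinary uniform bound.

Extend $U$ by $U(0)$ for $t<0$ and by $U(T)$ for $t>T$. We work on a compact subinterval of $(0,T)$. Our kernels are Schwartz functions at scale $\ep$, so the failure of the equations outside $(0,T)$ causes errors smaller than any power of $\ep$. We omit them.

\subsection{A commutator estimate adapted to the dispersion}

\Step{1} \emph{Regularity in time.} Mollify in space at scale $l\le1$ with an even kernel. By \eqref{i1} and \eqref{i4},
\[
|U-U_l|\le Cl^\beta,\quad|\partial_tU_l|\le Cl^{\beta-2},\qquad|\vr-\vr_l|\le Cl^{1+\beta},\quad|\partial_t\vr_l|\le Cl^{\beta-1}.
\]
Write $\delta f=f(t-s,x-y)-f(t,x)$ and $d=|y|+|s|^{1/2}$. The choice $l=|s|^{1/2}$ yields
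\begin{equation}\label{e1}
|\delta U|\le Cd^\beta,\qquad|\delta\vr|\le Cd,\qquad|\delta\vr+y\cdot\nabla\vr(t,x)|\le Cd^{1+\beta}.
\end{equation}

\Step{2} \emph{The mollifier.} Let $\chi_{\min}=\min\chi(\vr)>0$. Choose a kernel $\psi(s,y)$ with Fourier transform $\hat\psi_1(\omega)\hat\psi_2(\xi)$. Both factors are real, even, smooth, compactly supported and equal to $1$ near the origin, and
\[
\hat\psi_2=1\ \text{ for }|\xi|\le1,\qquad\hat\psi_1=0\ \text{ for }\omega^2\ge\chi_{\min}/2.
\]
All moments of $\psi$ of positive order vanish. For a kernel $k$ put $k_\ep(s,y)=\ep^{-5}k(s/\ep^2,y/\ep)$, and write $f^\ep=\psi_\ep*f$. We claim that
\begin{equation}\label{e2}
(y\psi_\ep)*\vr=O(\ep^3).
\end{equation}

Fix a point $z$, and let $\vr_*=\vr(z)$ and $\chi_*=\chi(\vr_*)$. The Fourier transform of $y_i\psi$ is supported where $|\xi|\ge1$ and $\omega^2\le\chi_{\min}/2$. There $\chi_*|\xi|^4-\omega^2\ge\chi_{\min}/2$. Hence $y_i\psi=(\partial_s^2+\chi_*\Delta^2)k$, with $k$ bounded in the Schwartz class uniformly in $z$. By \eqref{i1} and \eqref{i4},
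\begin{multline*}
(\partial_t^2+\chi_*\Delta^2)\vr=\Div\Div\mathcal T(U)+\Div(\alpha J-\vr\nabla V)\\
-\Delta^2\big[\Xi(\vr)-\Xi(\vr_*)-\chi_*(\vr-\vr_*)\big].
\end{multline*}
The value of $(y_i\psi_\ep)*\vr$ at $z$ is the convolution of this right-hand side with $\ep^5k_\ep$. Move all derivatives to the kernel. The fields $\mathcal T(U)$ and $\alpha J-\vr\nabla V$ are bounded, and the bracket is $O(d^2)$ around $z$ by \eqref{e1}. This proves \eqref{e2}.

\Step{3} \emph{The commutators.} Taylor expansion about $U(z)$ and \eqref{e1} give
\begin{equation}\label{e3}
\mathcal T(U)^\ep-\mathcal T(U^\ep)=O(\ep^{2\beta}).
\end{equation}
Since $\vr^\ep-\vr=O(\ep^{1+\beta})$ and $\ep^3\le\ep^{2+2\beta}$, expansion to second order gives
\[
\Xi(\vr)^\ep-\Xi(\vr^\ep)=\tfrac12\chi'(\vr)\int\psi_\ep\,(\delta\vr)^2\,{\rm d}s\,{\rm d}y+O(\ep^{2+2\beta}).
\]
Write $\delta\vr=-y\cdot\nabla\vr+O(d^{1+\beta})$ and use the vanishing moments of $\psi$. The integral then equals $-2\nabla\vr\cdot\big((y\psi_\ep)*\vr\big)+O(\ep^{2+2\beta})$. By \eqref{e2},
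\begin{equation}\label{e4}
\Xi(\vr)^\ep-\Xi(\vr^\ep)=O(\ep^{2+2\beta}).
\end{equation}

\Step{4} \emph{The energy.} For small $\ep$, $\vr^\ep$ is bounded away from zero. The smooth fields $(\vr^\ep,J^\ep,V^\ep)$ solve \eqref{i1}--\eqref{i3} with the additional force
\[
\Div\big(\mathcal T(U^\ep)-\mathcal T(U)^\ep\big)+\nabla\Delta\big(\Xi(\vr)^\ep-\Xi(\vr^\ep)\big)+(\vr\nabla V)^\ep-\vr^\ep\nabla V^\ep.
\]
Multiply the momentum equation by $J^\ep/\vr^\ep$ and integrate. The spatial derivatives of $J^\ep/\vr^\ep$ of order $j\ge1$ are $O(\ep^{\beta-j})$. After integration by parts, \eqref{e3} and \eqref{e4} show that the additional force contributes $O(\ep^{3\beta-1})+o(1)$. Letting $\ep\to0$, we obtain the positive half of Onsager's conjecture.

\begin{Theorem}\label{Te}
Let $(\vr,J)$ be a weak solution of \eqref{i1}--\eqref{i3} with
\[
\nabla\vr,\ J\in L^\infty(0,T;C^\beta(\Omega;\R^3)),\qquad\beta>1/3.
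\]
Then the energy balance \eqref{i5} holds on $[0,T]$.
\end{Theorem}

\begin{Remark}
Theorem \ref{Te} asks for one derivative of the density less than \cite{DGST}. It does not contain that result, which is set in Besov spaces and gives the local balance.
\end{Remark}

\subsection{Concluding remarks}

\begin{itemize}
\item Theorems \ref{T1} and \ref{Te} identify $1/3$ as the critical exponent for all $K$, $p$ and $\alpha$. Below it, even a smooth density together with the exact energy balance does not determine the momentum from its initial value.

\item Theorem \ref{T2} does not use the form of $h$. With $\alpha=0$ and $h=-P'(\vr)$ it applies to the barotropic Euler system. With $\alpha=0$, $\vr=1$ and $h=0$ it applies to the incompressible one. In both cases it gives non-uniqueness under the local energy inequality for $\beta<1/4$, compared with $\beta<1/7$ in \cite{GK,DK}.

\item We do not treat vacuum or the endpoint $\beta=1/3$, and we do not obtain the local energy inequality for $1/4\le\beta<1/3$. The reason for the last restriction is visible in \eqref{c4}. The errors in $S$ and $q$ have the same size, but the next wave cancels the first with the square of its amplitude and the second with the cube.
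\end{itemize}

\begin{thebibliography}{99}
\bibitem{AM} P. Antonelli, P. Marcati. On the finite energy weak solutions to a system in quantum fluid dynamics. \emph{Comm. Math. Phys.} 287 (2009).
\bibitem{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi, V. Vicol. Onsager's conjecture for admissible weak solutions. \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{CL} A. Cheskidov, X. Luo. Sharp nonuniqueness for the Navier-Stokes equations. \emph{Invent. Math.} 229 (2022).
\bibitem{CET} P. Constantin, W. E, E. S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165 (1994).
\bibitem{DRS} S. Daneri, E. Runa, L. Sz\'ekelyhidi. Non-uniqueness for the Euler equations up to Onsager's critical exponent. \emph{Ann. PDE} 7 (2021).
\bibitem{DaS} S. Daneri, L. Sz\'ekelyhidi. Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 224 (2017).
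\bibitem{DGST} T. D\c ebiec, P. Gwiazda, A. \'Swierczewska-Gwiazda, A. Tzavaras. Conservation of energy for the Euler-Korteweg equations. \emph{Calc. Var. Partial Differential Equations} 57 (2018).
\bibitem{DK} C. De Lellis, H. Kwon. On nonuniqueness of H\"older continuous globally dissipative Euler flows. \emph{Anal. PDE} 15 (2022).
\bibitem{DS1} C. De Lellis, L. Sz\'ekelyhidi. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 195 (2010).
\bibitem{DS2} C. De Lellis, L. Sz\'ekelyhidi. Dissipative continuous Euler flows. \emph{Invent. Math.} 193 (2013).
\bibitem{DFM} D. Donatelli, E. Feireisl, P. Marcati. Well/ill posedness for the Euler-Korteweg-Poisson system and related problems. \emph{Comm. Partial Differential Equations} 40 (2015).
\bibitem{GK} V. Giri, H. Kwon. On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations. \emph{Arch. Ration. Mech. Anal.} 245 (2022).
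\bibitem{GKN} V. Giri, H. Kwon, M. Novack. The $L^3$-based strong Onsager theorem. arXiv:2305.18509.
\bibitem{GR} V. Giri, R.-O. Radu. The Onsager conjecture in 2D: a Newton-Nash iteration. \emph{Invent. Math.} 238 (2024).
\bibitem{I1} P. Isett. A proof of Onsager's conjecture. \emph{Ann. of Math.} 188 (2018).
\bibitem{I2} P. Isett. Nonuniqueness and existence of continuous, globally dissipative Euler flows. \emph{Arch. Ration. Mech. Anal.} 244 (2022).
\bibitem{Ka} A. K\"all\'en. Isometric embedding of a smooth compact manifold with a metric of low regularity. \emph{Ark. Mat.} 16 (1978).
\bibitem{Ko} H. Komatsu. Ultradifferentiability of solutions of ordinary differential equations. \emph{Proc. Japan Acad. Ser. A} 56 (1980).
\bibitem{MQ} S. Mao, P. Qu. An Onsager-type theorem for the compressible Euler equations. arXiv:2610.41499.
\end{thebibliography}

\end{document}
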